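\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\hcoker}{/\!\!/}

\title{A note on higher torsion of $5$-disc bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

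\begin{document}
\begin{abstract}
We prove that for every $k\geq 1$ the Farrell--Hsiang class in degree $4k$ is realised by a smooth bundle of $5$-discs that is trivial along the boundary, and likewise in all higher odd dimensions. Consequently the stabilisation map from the concordances of $D^d$ to the algebraic $K$-theory of $\bZ$ is onto on all rational homotopy groups as soon as $d\geq 4$, and this bound is optimal. The proof adapts an idea of Nariman and Prigge from foliation theory to spaces of embeddings.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Diff_\partial(D^d)$ be the group of diffeomorphisms of the $d$-disc that fix the boundary. For a compact manifold $M$ let $C(M)$ be the group of concordances, that is, of diffeomorphisms of $M\times I$ fixing $M\times\{0\}\cup\partial M\times I$. Taking products with an interval defines stabilisation maps $C(M)\to C(M\times I)$, and we write $\mathcal C(M)$ for the colimit. By Waldhausen's theorem \cite{WJR13} and Borel's computation \cite{Bor74}, for $j\geq1$ we have
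\begin{equation}\label{stable}
 \pi_j(\B\mathcal C(*))\otimes\bQ\cong K_{j+1}(\bZ)\otimes\bQ\cong
 \begin{cases}\bQ& \text{if $4$ divides $j$,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Farrell and Hsiang \cite{FH78} showed that these groups give classes in $\pi_{4k}(\B\Diff_\partial(D^d))$ if $d$ is odd and $4k$ lies in the concordance stable range, which is at least about $d/3$ \cite{Igu88}. The range was extended by Krannich \cite{Kra22} and by Krannich and Randal-Williams \cite{KRW21}, who compute the rational homotopy groups of $\B\Diff_\partial(D^d)$ up to degree about $3d/2$. There is also an explicit construction due to Hatcher (see \cite{Igu02}). Its input is a vector bundle over $S^{4k}$ with $p_k\neq0$, so that the dimension of the resulting discs grows with $k$.

This raises the question of whether the classes \eqref{stable} all exist in one fixed dimension, and how small that dimension can be. In low dimensions there is no stable range to appeal to. Watanabe \cite{Wat09} found many classes in $\pi_*(\B\Diff_\partial(D^5))$, but these are detected by configuration space integrals, and we know of no earlier construction of any of the classes \eqref{stable} for $D^5$ or for the concordances of a $4$-manifold.

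We detect the classes by Igusa's higher Franz--Reidemeister torsion. It assigns natural classes $\tau_k(E)\in H^{4k}(B;\bR)$, $k\geq 1$, to every smooth bundle $E\to B$ with compact oriented fibres on whose rational homology $\pi_1(B)$ acts trivially. We only use the following properties, for which we refer to \cite{Igu08}.
\begin{enumerate}[(T1)]
\item If $E$ is obtained by gluing two such bundles $E_1$ and $E_2$ along a codimension $0$ subbundle $E_0$ of their boundaries, which is again such a bundle, then $\tau_k(E)=\tau_k(E_1)+\tau_k(E_2)-\tau_k(E_0)$.
\item If $\xi$ is an oriented vector bundle over $E$, then $\tau_k(D(\xi))=\tau_k(E)$.
\item If $E$ is the unit circle bundle of a complex line bundle $\lambda$, then $\tau_k(E)=\alpha_k\,c_1(\lambda)^{2k}$ for a universal constant $\alpha_k\neq0$.
\item If $E$ is as in (T3) and $\xi$ is an oriented vector bundle of rank $r+1\geq2$ over $E$, then $\tau_k(S(\xi))=\chi(S^r)\,\tau_k(E)$.
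\end{enumerate}
Property (T4) is a special case of Igusa's transfer axiom. The transfer term in that axiom vanishes here because the vertical tangent bundle of $E$ is trivial. Our main result answers the question above.

\begin{thm}\label{MAIN}
For every odd $d\geq5$ and every $k\geq1$ the homomorphism
\[\tau_k\colon\pi_{4k}(\B\Diff_\partial(D^d))\longrightarrow\bR\]
is nonzero.
\end{thm}

\begin{cor}\label{concordance}
For every $d\geq4$ and every $j\geq 1$ the stabilisation map
\[\pi_j(\B C(D^d))\otimes\bQ\longrightarrow \pi_j(\B\mathcal C(*))\otimes\bQ\cong K_{j+1}(\bZ)\otimes\bQ\]
is surjective. Moreover, $\pi_{4k-1}(C(M))\otimes\bQ\neq0$ for all $k\geq1$ and every nonempty compact smooth manifold $M$ of dimension at least $4$.
\end{cor}
\begin{proof}
An element of $\pi_{4k}(\B C(D^d))$ has an underlying $D^{d+1}$-bundle, and by (T2) its torsion is unchanged by stabilisation. So $\tau_k$ is defined on $\pi_{4k}(\B\mathcal C(*))$, and by Theorem \ref{MAIN} the composite
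\[\B\Diff_\partial(D^5)\longrightarrow\B C(D^4)\longrightarrow\B C(D^d)\longrightarrow\B\mathcal C(*)\]
is nonzero on $\pi_{4k}\otimes\bQ$. The first claim follows from \eqref{stable}. For the second, choose a disc $D^d\subset M$ of codimension $0$. The map $\mathcal C(D^d)\to\mathcal C(M)$ is split injective on homotopy groups, since $\mathcal C(-)$ is a homotopy functor \cite{WJR13}, so the classes just found survive in $C(M)$.
\end{proof}

\begin{rem}
Both bounds are optimal. By the theorems of Smale and Hatcher \cite{Hat83}, the groups $\Diff_\partial(D^3)$ and $C(D^2)$ are contractible, so $C(D^3)\simeq\Diff_\partial(D^4)$. The torsion vanishes on $\B\Diff_\partial(D^{2n})$ for all $n$. Indeed, after capping off with a trivial disc bundle it is a multiple of a Miller--Morita--Mumford class \cite{Igu08}, and that class is zero because the bundle is topologically trivial by the Alexander trick. As $\tau_k$ detects the group \eqref{stable}, the map in Corollary \ref{concordance} is zero for $d=3$.
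\end{rem}

The idea of the proof comes from work on foliated sphere bundles. Nariman \cite{Nar23} observed that a free torus action on a manifold has fixed points on the section space appearing in the Mather--Thurston theorem, because the fibre is highly connected compared with the dimension of the orbit space. Prigge \cite{Pri24} treated a family of non-free circle actions on $S^3$ without constructing any fixed points, by showing that rationally they are as good as the free one.

We apply this principle to the action of $S^1$ on $\Emb(S^1,\bR^d)$ by reparametrisation. This action has no fixed points. However, the layers of the Goodwillie--Weiss tower are section spaces with highly connected fibres over configuration spaces of the circle, on which $S^1$ acts with finite stabilisers. So there are rational homotopy fixed points: for any $N$, some circle bundle over $\CP^N$ with nonzero Euler class embeds fibrewise in $\CP^N\times D^d$, with $d$ independent of $N$. A tubular neighbourhood of this family of circles comes from an honest circle action. We replace it by another $S^1$-manifold with the same boundary, fundamental group and homology, but with different exceptional orbits. The fibre remains a disc, while the torsion changes.

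That the higher torsion of an $S^1$-manifold counts its orbits is familiar from Bunke's work on analytic torsion \cite{Bun00}, and the use of two coprime isotropy groups to cancel homology goes back to Conner and Floyd \cite{CF59}.

\section{Main result}
For an $S^1$-space $A$ we write $A_N=S^{2N+1}\times_{S^1}A$ for the associated bundle over $\CP^N$, and $t\in H^2(\CP^N;\bZ)$ for a generator. For $m\geq 1$ let $A[m]$ be the same space with $\lambda\in S^1$ acting as $\lambda^m$. The map
\[f_m\colon\CP^N\longrightarrow\CP^N,\qquad [z_0:\dots:z_N]\longmapsto[z_0^m:\dots:z_N^m]\]
satisfies $f_m^*t=mt$ and $f_m^*A_N\cong A[m]_N$. We will deduce Theorem \ref{MAIN} from the following statement.

\begin{prop}\label{embedding}
Let $d\geq4$. Let $Z$ be a circle on which $S^1$ acts through a nontrivial character, let $U$ be an orthogonal $S^1$-representation of dimension $d-1$, and put $X=Z\times D(U)$. For every $N$ there is an $m\geq1$ such that $X[m]_N$ embeds fibrewise in the trivial bundle $\CP^N\times\bR^d$.
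\end{prop}

The maps $f_m$ serve to remove torsion obstructions.

\begin{lem}\label{torsion}
Let $P\to\CP^N$ be a fibration with nonempty fibres whose homotopy groups $\pi_i$, $i\geq1$, are torsion groups at all base points. Then $f_m$ lifts to $P$ for some $m\geq1$.
\end{lem}
\begin{proof}
The maps $f_m$ preserve each $\CP^j$ and satisfy $f_mf_{m'}=f_{mm'}$. By induction on $j$, and after pulling $P$ back along one of them, we may assume that there is a section $s$ over $\CP^{j-1}$. It defines a homomorphism
\[\bZ\cong\pi_{2j}(\CP^j,\CP^{j-1})\longrightarrow\pi_{2j}(\CP^N,P)\cong\pi_{2j-1}(\text{fibre}),\]
and the image of the generator is the obstruction to extending $s$ over $\CP^j$. Let $m$ be its order. Since $f_m$ acts on the source by $m^j$, the map $s\circ f_m$ extends to a lift of $f_m$ over $\CP^j$.
\end{proof}

The next lemma is the form in which we use the idea of \cite{Nar23,Pri24}.

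\begin{lem}\label{sections}
Let $\delta\geq1$, and let $(A,A')$ be a finite $S^1$-CW pair whose relative cells have the form $S^1/H\times D^a$ with $H$ finite and $a<\delta$. Let $F\to A_{N+\delta}$ be a fibration with $\delta$-connected fibres, and let $s$ be a section over $A'_{N+\delta}$. Then for some $m\geq1$ the pullback of $F$ to $A[m]_N$ has a section that extends the pullback of $s$.
\end{lem}
\begin{proof}
Put $N'=N+\delta$. The pair $(A_{N'},A'_{N'})$ is built by attaching spaces $(S^{2N'+1}/H)\times D^a$ with $a<\delta$. A lens space $S^{2N'+1}/H$ has no cohomology in degrees $1,\dots,2N'$ with coefficients in any local system $\mathcal V$ of $\bQ$-vector spaces. Therefore
\begin{equation}\label{vanishing}
H^i(A_{N'},A'_{N'};\mathcal V)=0\qquad\text{for }\delta\leq i\leq 2N'.
\end{equation}
Let $\rho\colon F\to F_\bQ$ be the fibrewise rationalisation, which we may take to be a fibration. The obstructions to extending $\rho s$ lie in the groups \eqref{vanishing} with $i\geq\delta+2$, so $\rho s$ extends over the relative $2N'$-skeleton. The pair $(A_N,A'_N)$ has relative dimension at most $2N+\delta\leq 2N'$. By cellular approximation we obtain a section $s_\bQ$ of $F_\bQ$ over $A_N$ that agrees with $\rho s$ on $A'_N$.

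Let $F'\to A_N$ be the pullback of $\rho$ along $s_\bQ$. Its fibres are $(\delta-1)$-connected and have torsion homotopy groups, and $s$ is a section of it over $A'_N$. Let $P\to\CP^N$ be the fibration whose fibre over $b$ is the space of sections of $F'$ over the fibre of $A_N$ at $b$ that extend $s$. The pair $(A,A')$ is finite and has relative dimension at most $\delta$. Hence these spaces are nonempty, and induction over the cells shows that their homotopy groups $\pi_i$, $i\geq1$, are torsion. By Lemma \ref{torsion} some $f_m$ lifts to $P$, and such a lift is a section of the required kind.
\end{proof}

We now recall what we need from embedding calculus. There is a tower
\[\Emb(Z,\bR^d)\longrightarrow\cdots\longrightarrow\cT_j\longrightarrow\cT_{j-1}\longrightarrow\cdots\longrightarrow\cT_1\]
that is natural for families of diffeomorphisms of $Z$ \cite{Wei99,BW13,Tur13}, so it gives a tower of fibrations over each $\CP^N$. It has the following properties.
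\begin{enumerate}[(E1)]
\item The space $\cT_1$ is naturally equivalent to the space of bundle monomorphisms $TZ\to T\bR^d$.
\item For $d\geq4$ the connectivity of $\Emb(Z,\bR^d)\to\cT_j$ tends to infinity with $j$ \cite{GW99,GK15}.
\item For $j\geq2$ let $A^j$ be the Fulton--MacPherson compactification of the space of unordered configurations of $j$ points in $Z$. A section $\sigma$ of $(\cT_{j-1})_N$ determines a fibration $F_\sigma\to (A^j)_N$ with a section over $(\partial A^j)_N$, compatibly with pullback in the base. The lifts of $\sigma$ to $(\cT_j)_N$ correspond to the extensions of this section over $(A^j)_N$. The fibres of $F_\sigma$ are homotopy fibres of
\[\Conf_{\{1,\dots,j\}}(\bR^d)\longrightarrow\operatorname*{holim}_{S\subsetneq\{1,\dots,j\}}\Conf_S(\bR^d),\]
and these are $(j-1)(d-2)$-connected.
\end{enumerate}
Property (E3) is Weiss' description of the layers \cite[\S9]{Wei99}. It holds for families, and over arbitrary points of $\cT_{j-1}$, because it comes from a natural pullback square: the one that describes how a map of truncated right modules extends from arity $j-1$ to arity $j$ (see \cite[\S4.4 and Remark 5.20]{KK24}).

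\begin{proof}[Proof of Prop.\ \ref{embedding}]
By (E2) we can choose $J$ such that $\Emb(Z,\bR^d)\to\cT_J$ is $2N$-connected. For $0\leq j\leq J$ put $N_j=N+\sum_{j<i\leq J}i$, so that $N_{j-1}=N_j+j$ and $N_J=N$. We will replace $X$ by some $X[m]$ finitely many times without changing the notation. This preserves the hypotheses, and sections that have already been constructed pull back along $f_m$.

After replacing $X$ by $X[2]$, the vector bundle $U_{N_0}$ admits a spin structure. Write $\nu$ for its pullback to $Z_{N_0}$, and note that the vertical tangent bundle $T^v$ of $Z_{N_0}$ is a trivial line bundle. Apply Lemma \ref{sections} with $(A,A')=(Z,\emptyset)$ and $\delta=1$ to the principal $\mathrm{Spin}(d)$-bundle of $T^v\oplus\nu$. This gives a trivialisation
\[T^v\oplus\nu\cong Z_{N_1}\times\bR^d.\]
By (E1) its restriction to $T^v$ is a section $\sigma_1$ of $(\cT_1)_{N_1}$ with normal bundle $\nu$.

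Suppose that $2\leq j\leq J$ and that $\sigma_1$ has been lifted to a section $\sigma_{j-1}$ of $(\cT_{j-1})_{N_{j-1}}$. Multiplying the $j$ points of a configuration exhibits $A^j$ as an equivariant bundle over a circle. Its fibre is a polytope of dimension $j-1$, the cyclohedron, and $S^1$ acts on the base with finite stabiliser. So $(A^j,\partial A^j)$ is an $S^1$-CW pair as in Lemma \ref{sections} with $\delta=j$. Since $d\geq4$ we have
\[(j-1)(d-2)\geq 2(j-1)\geq j,\]
so the fibres in (E3) are $j$-connected. Lemma \ref{sections} then provides a lift $\sigma_j$ over $\CP^{N_j}$.

Finally, by the choice of $J$ the section $\sigma_J$ lifts up to homotopy to a fibrewise embedding $Z_N\to\CP^N\times\bR^d$. Its derivative is homotopic to $\sigma_1$, so its normal bundle is isomorphic to $\nu$. A fibrewise tubular neighbourhood is then an embedding of $D(\nu)=X_N$.
\end{proof}

\begin{rem}
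The proposition shows that $H^*(\B S^1;\bQ)$ injects into the cohomology of $\Emb(X,\bR^d)\hcoker S^1$. The same holds for a torus $T$ that acts linearly on $U$ and through a nontrivial character on $Z$, by the detection argument of \cite{Pri24}. An element of the kernel is a polynomial on the Lie algebra of $T$ that vanishes on every rational line outside one hyperplane, so it is zero.
\end{rem}

From now on $d\geq5$ is odd. Let $G\subset S^1$ be the group of sixth roots of unity, and let
\[U=\bC^2\oplus\bR^{d-5},\qquad \lambda\cdot(z_1,z_2,x)=(\lambda^3z_1,\lambda^2z_2,x).\]
For a $G$-manifold $A$ we write $\widehat A=S^1\times_GA$. This is an $S^1$-manifold that fibres over $Z=S^1/G$; it is the mapping torus of a generator of $G$. If $D\subset U$ is a round disc centred at the origin, then $[\lambda,u]\mapsto(\lambda G,\lambda u)$ identifies $\widehat D$ with the manifold $X=Z\times D$ of Proposition \ref{embedding}.

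In the next section we construct a compact $G$-manifold $Y$ with $\partial Y=\partial D$ that has the following two properties. The projection $\widehat Y\to Z$ is an isomorphism on $\pi_1$ and on integral homology (Lemma \ref{circle}), and
\begin{equation}\label{difference}
\tau_k(\widehat Y_N)-\tau_k(\widehat D_N)=2(2^{2k}-1)(3^{2k}-1)\,\alpha_k\,t^{2k}
\end{equation}
for $N\geq 2k$ (Lemma \ref{count}).

\begin{proof}[Proof of Thm.\ \ref{MAIN}]
Let $N\geq2k$. By Proposition \ref{embedding} there is an $m\geq1$ and a fibrewise embedding of $\widehat D[m]_N$ in $\CP^N\times\inte D^d$. Define
\[E=\bigl(\CP^N\times D^d\smallsetminus\inte\widehat D[m]_N\bigr)\cup\widehat Y[m]_N,\]
where the two parts are glued along $\partial\widehat D[m]_N=\partial\widehat Y[m]_N$. This is a smooth bundle over $\CP^N$ with boundary $\CP^N\times S^{d-1}$.

Its fibre is $M=Q\cup\widehat Y$, where $Q=D^d\smallsetminus\inte\widehat D$. The projections of $\widehat D$ and $\widehat Y$ to $Z$ agree on the common boundary and give maps
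\[D^d=Q\cup\widehat D\longrightarrow Q\cup_{\partial\widehat D}Z\longleftarrow Q\cup\widehat Y=M.\]
By Lemma \ref{circle} and the theorems of van Kampen and Mayer--Vietoris, both maps are isomorphisms on $\pi_1$ and on homology. So $M$ is a compact contractible manifold of dimension $d\geq5$ with boundary $S^{d-1}$, and hence is diffeomorphic to $D^d$; see \cite[\S9]{Mil65}, which includes the case $d=5$. Thus $E$ is classified by a map $\CP^N\to\B\Diff_\partial(D^d)$.

We apply (T1) to $E$ and to the trivial bundle $\CP^N\times D^d$, whose torsion is zero, and subtract. Together with \eqref{difference} and naturality along $f_m$ this gives
\[\tau_k(E)=2m^{2k}(2^{2k}-1)(3^{2k}-1)\,\alpha_k\,t^{2k}\neq0.\]
Hence $\tau_k$ is nonzero on $H_{4k}(\B\Diff_\partial(D^d);\bQ)$.

Boundary connected sum makes $\B\Diff_\partial(D^d)$ a connected homotopy associative $H$-space. By (T1) the class $\tau_k$ is primitive, so it vanishes on Pontrjagin products of homology classes of positive degree. By the Milnor--Moore theorem \cite{MM65} the rational homology is generated as an algebra by the image of the Hurewicz map. Therefore $\tau_k$ is nonzero on $\pi_{4k}$.
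\end{proof}

\section{Two facts about \texorpdfstring{$Y$}{Y}}
It remains to construct $Y$ and to verify the two properties used above. Let $\omega=e^{2\pi i/3}$, and let $\Gamma\subset\bC^2\subset U$ be the union of the six straight segments that join one of the points $(\pm1,0)$ to one of the points $(0,\omega^j)$. This is a $G$-invariant complete bipartite graph. It has one free orbit of edges and two orbits of vertices, with stabilisers of order $3$ and $2$. Let $R$ be an invariant regular neighbourhood of $\Gamma$ made of round balls about the vertices and tubes $I\times D^{d-2}$ about the edges, with corners smoothed. We take the disc $D$ large enough to contain $R$ in its interior. Let $S=U\cup\{\infty\}\cong S(U\oplus\bR)$, and set
\[Y=(D\smallsetminus\inte R)\cup_{\partial R}(S\smallsetminus\inte R).\]
This is a compact orientable $G$-manifold of dimension $d-1$ with $\partial Y=\partial D$.

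\begin{lem}\label{circle}
The projection $\widehat Y\to Z$ induces an isomorphism on fundamental groups and on integral homology.
\end{lem}
\begin{proof}
As $d-1\geq4$, general position shows that the complements of $\Gamma$ in $D$ and in $S$ are simply connected. Since $\partial R$ is connected, $Y$ is simply connected, which proves the claim about fundamental groups.

The graph $\Gamma$ is the join of two points and three points. So the generator $g=e^{2\pi i/6}$ of $G$ acts on $H_1(\Gamma;\bZ)\cong\bZ^2$ with eigenvalues $-\omega$ and $-\bar\omega$, and its characteristic polynomial is $x^2-x+1$. This polynomial has value $1$ at $x=1$, so $g-1$ is invertible on $H_1(\Gamma;\bZ)$. By the Wang sequence $\widehat R\to Z$ is a homology isomorphism, and hence $H_*(\widehat D,\widehat R)=0$.

Put $W=D\smallsetminus\inte R$. Excision gives $H_*(\widehat W,\partial\widehat R)=0$. The manifold $\widehat W$ is orientable with boundary $\partial\widehat R\sqcup\partial\widehat D$, so Poincar\'e--Lefschetz duality gives $H_*(\widehat W,\partial\widehat D)=0$ as well. Now $Y$ is obtained from the disc $D_\infty=S\smallsetminus\inte D$ by attaching one copy of $W$ along $\partial D$ and then a second copy along $\partial R$. Therefore $\widehat D_\infty\to\widehat Y$ is a homology isomorphism. The projection $\widehat D_\infty\to Z$ is a homotopy equivalence, and the claim follows.
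\end{proof}

\begin{lem}\label{count}
For $N\geq2k$ we have $\tau_k(\widehat Y_N)-\tau_k(\widehat D_N)=2(2^{2k}-1)(3^{2k}-1)\,\alpha_k\,t^{2k}$.
\end{lem}
\begin{proof}
For a compact $G$-manifold $A$ with an invariant orientation, define $\theta(A)\in\bR$ by $\tau_k(\widehat A_N)=\theta(A)\,\alpha_k\,t^{2k}$. This is possible because $\CP^N$ is simply connected and $H^{4k}(\CP^N;\bR)$ is spanned by $t^{2k}$. By (T1) the number $\theta$ satisfies inclusion--exclusion under gluing.

For a subgroup $H\subset G$, the circle bundle $(S^1/H)_N$ has Euler class $\pm|H|\,t$. So if $V$ is an oriented $H$-representation of dimension at least $2$, then (T2)--(T4) give
\[\theta(G\times_HD(V))=|H|^{2k},\qquad \theta(G\times_HS(V))=\chi(S(V))\,|H|^{2k}.\]
In particular $\theta(D)=6^{2k}$, and $\theta(S)=2\cdot6^{2k}$ because $S$ has even dimension.

The manifold $R$ is obtained from two orbits of balls by attaching $G\times I\times D^{d-2}$ along $G\times\partial I\times D^{d-2}$. Hence
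\[\theta(R)=3^{2k}+2^{2k}+1-2=3^{2k}+2^{2k}-1.\]
The boundaries of these balls are spheres of odd dimension and have $\theta=0$. We obtain $\partial R$ from them by replacing $G\times\partial I\times D^{d-2}$ with $G\times I\times S^{d-3}$. Both of these have $\theta=2$, the second because $d-3$ is even. Hence $\theta(\partial R)=0$. Inclusion--exclusion now gives
\[\theta(Y)=\bigl(\theta(D)-\theta(R)\bigr)+\bigl(\theta(S)-\theta(R)\bigr),\]
and therefore
\[\theta(Y)-\theta(D)=2\,(6^{2k}-3^{2k}-2^{2k}+1)=2(2^{2k}-1)(3^{2k}-1).\qedhere\]
\end{proof}

\begin{thebibliography}{KRW21}
\bibitem[BW13]{BW13} P.~Boavida de Brito and M.~Weiss, \emph{Manifold calculus and homotopy sheaves}, Homology Homotopy Appl. \textbf{15} (2013).
\bibitem[Bor74]{Bor74} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974).
\bibitem[Bun00]{Bun00} U.~Bunke, \emph{Equivariant higher analytic torsion and equivariant Euler characteristic}, Amer. J. Math. \textbf{122} (2000).
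\bibitem[CF59]{CF59} P.~E. Conner and E.~E. Floyd, \emph{On the construction of periodic maps without fixed points}, Proc. Amer. Math. Soc. \textbf{10} (1959).
\bibitem[FH78]{FH78} F.~T. Farrell and W.~C. Hsiang, \emph{On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds}, Proc. Sympos. Pure Math. \textbf{32}, Part 1, Amer. Math. Soc., 1978.
\bibitem[GK15]{GK15} T.~G. Goodwillie and J.~R. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. \textbf{8} (2015).
\bibitem[GW99]{GW99} T.~G. Goodwillie and M.~Weiss, \emph{Embeddings from the point of view of immersion theory: Part II}, Geom. Topol. \textbf{3} (1999).
\bibitem[Hat83]{Hat83} A.~Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$}, Ann. of Math. \textbf{117} (1983).
\bibitem[Igu88]{Igu88} K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory \textbf{2} (1988).
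\bibitem[Igu02]{Igu02} K.~Igusa, \emph{Higher Franz--Reidemeister torsion}, AMS/IP Stud. Adv. Math. \textbf{31}, 2002.
\bibitem[Igu08]{Igu08} K.~Igusa, \emph{Axioms for higher torsion invariants of smooth bundles}, J. Topol. \textbf{1} (2008).
\bibitem[Kra22]{Kra22} M.~Krannich, \emph{A homological approach to pseudoisotopy theory. I}, Invent. Math. \textbf{227} (2022).
\bibitem[KK24]{KK24} M.~Krannich and A.~Kupers, \emph{$\infty$-operadic foundations for embedding calculus}, arXiv:2409.10991.
\bibitem[KRW21]{KRW21} M.~Krannich and O.~Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative}, arXiv preprint, 2021.
\bibitem[Mil65]{Mil65} J.~Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.
\bibitem[MM65]{MM65} J.~Milnor and J.~Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. \textbf{81} (1965).
\bibitem[Nar23]{Nar23} S.~Nariman, \emph{On invariants of foliated sphere bundles}, arXiv:2308.16310.
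\bibitem[Pri24]{Pri24} N.~Prigge, \emph{A note on invariants of foliated $3$-sphere bundles}, arXiv preprint, 2024.
\bibitem[Tur13]{Tur13} V.~Turchin, \emph{Context-free manifold calculus and the Fulton--MacPherson operad}, Algebr. Geom. Topol. \textbf{13} (2013).
\bibitem[WJR13]{WJR13} F.~Waldhausen, B.~Jahren and J.~Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Stud. \textbf{186}, 2013.
\bibitem[Wat09]{Wat09} T.~Watanabe, \emph{On Kontsevich's characteristic classes for higher-dimensional sphere bundles II: higher classes}, J. Topol. \textbf{2} (2009).
\bibitem[Wei99]{Wei99} M.~Weiss, \emph{Embeddings from the point of view of immersion theory: Part I}, Geom. Topol. \textbf{3} (1999).
\end{thebibliography}
\end{document}
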